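\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathtools, fullpage, enumerate, url}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\def\C{{\mathbb{C}}}
\def\Z{{\mathbb{Z}}}
\def\Q{{\mathbb{Q}}}
\def\F{{\mathbb{F}_2}}
\def\z{{\zeta}}
\def\zm{{\zeta^{\mathfrak{m}}}}
\def\im{{\mathrm{I}^{\mathfrak{m}}}}
\def\ic{{\mathrm{I}}}
\def\cH{{\mathcal{H}}}
\def\cX{{\mathcal{X}}}
\def\Hb{{\overline{\mathcal{H}}}}
\def\Xb{{\overline{\mathcal{X}}}}
\def\gmot{{\mathfrak{g}^{\mathfrak{m}}}}
\def\gb{{\overline{\mathfrak{g}}}}
\def\qpoly{{\Q\langle e_0,e_1\rangle}}
\def\fpoly{{\F\langle e_0,e_1\rangle}}
\def\tpoly{{\F\langle t_2,t_3\rangle}}
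\def\proj{{\mathbb{P}^1\setminus\{0,1,\infty\}}}
\def\bk{{\mathbf{k}}}
\def\bl{{\mathbf{l}}}
\def\sa{{\mathsf{a}}}
\def\sr{{\mathsf{b}}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\len}{len}

\title{Motivic Multiple Zeta Values Modulo Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the structure of motivic multiple zeta values modulo $2$. Goncharov's coproduct is well defined there without setting $\zeta(2)=0$, and the Hoffman basis identifies the resulting Hopf algebra with the shuffle algebra on the letters $2$ and $3$. Two substitution rules on block decompositions give the Hoffman expansion of every value, and so all relations, modulo $2$. We deduce a closed formula modulo $2$ for generators of the motivic Lie algebra in all block degrees, an analogue of the Broadhurst--Kreimer formula, and an $f$-alphabet over $\mathbb{Z}_{(2)}$.
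\end{abstract}

\maketitle

\section{Introduction}
A multiple zeta value (MZV) of weight $k_1+\cdots+k_r$ and depth $r$ is a sum
$$\z(k_1,\ldots,k_r):=\sum_{0<n_1<\cdots<n_r}\frac{1}{n_1^{k_1}\cdots n_r^{k_r}},\qquad k_r\geq 2.$$
There are $2^{N-2}$ of these in weight $N\geq2$, and a central problem is to describe the relations among them. Zagier and Hoffman \cite{hoffman} predicted the following answer.

\begin{conj}\label{zh}
The values $\z(k_1,\ldots,k_r)$ with all $k_i\in\{2,3\}$ form a basis of the $\Q$-span of MZVs. In particular, the dimension in weight $N$ is $d_N$, where $d_0=d_2=1$, $d_1=0$ and
$$d_N=d_{N-2}+d_{N-3}.$$
\end{conj}

\begin{example}\label{lowweight}
In weights $4$ and $5$ we have
\begin{align*}
\z(4)&=\tfrac43\z(2,2), & \z(5)&=\tfrac45\z(2,3)+\tfrac65\z(3,2),\\
\z(1,3)&=\tfrac13\z(2,2), & \z(1,4)&=-\tfrac15\z(2,3)+\tfrac15\z(3,2).
\end{align*}
\end{example}

Brown \cite{brown} proved Conjecture \ref{zh} for the algebra $\cH$ of motivic MZVs. The structure behind his theorem is not that of a two letter alphabet, however. The algebra $\cH$ is acted on by the motivic Lie algebra
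$$\gmot\cong\Lie[\sigma_3,\sigma_5,\ldots],$$
which has infinitely many generators, and $\z(2)$ has to be set to zero before one obtains a Hopf algebra. The recursion for $d_N$ appears only at the end, through the identity
$$\frac{1}{1-t^2}\cdot\frac{1}{1-t^3-t^5-\cdots}=\frac{1}{1-t^2-t^3}.$$

Relations modulo products can be read off from the coefficients of the $\sigma_{2k+1}$, viewed as elements of $\qpoly$, and one usually studies these through a filtration. For the depth filtration, the leading terms satisfy extra relations coming from cusp forms, and the resulting dimensions are the subject of the Broadhurst--Kreimer conjecture \cite{bk,depthgraded}. The block filtration, which grew out of work of Charlton \cite{charlton} and Brown, behaves better. Keilthy \cite{keilthy} computed the leading terms of the $\sigma_{2k+1}$ for it and proved that they generate a free Lie algebra. He asked for a complete set of block graded relations, and for a way of lifting from the graded Lie algebra to $\gmot$. His block shuffle relations were lifted by Hirose and Sato \cite{hs}.

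Recent progress has come from the prime $2$. OpenAI \cite{openai} proved the Deligne--Drinfeld conjecture, so that the associator relations give all relations in $\cH$, by bounding leading terms in characteristic $2$; see also \cite{willwacher,markarian}. Hirose \cite{hirose} gave a second proof, and showed that Hoffman expansions have odd denominators, as conjectured in \cite{hs}. His expansion in weight $N$ is obtained by inverting a matrix of size $2^{N-2}-d_N$.

Here we show that modulo $2$ the whole structure can be written down, and that it is that of a two letter alphabet. Let $\Hb$ be the reduction modulo $2$ of the $\Z_{(2)}$-span of motivic MZVs. We encode an iterated integral $\im(a_0;a_1,\ldots,a_N;a_{N+1})$ by writing $\sa$ where two neighbouring entries differ and $\sr$ where they agree, so that the letters $\sr$ separate the alternating blocks.

\begin{thm}\label{main}
Let $T_2$ and $T_3$ be the derivations of $\F\langle\sa,\sr\rangle$ which annihilate $\sr$ and satisfy
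$$T_2(\sa)=\sa\sa\sa+\sr\sa\sr,\qquad T_3(\sa)=\sa\sa\sr\sa+\sa\sr\sa\sa+\sr\sr\sa\sr+\sr\sa\sr\sr.$$
\begin{enumerate}[\upshape(i)]
\item Modulo $2$, the coefficient of $\zm(k_1,\ldots,k_r)$ in the Hoffman expansion of a motivic iterated integral is the coefficient of its code in $T_{k_r}\cdots T_{k_1}(\sa)$.
\item The transposes of $T_2$ and $T_3$ induce an isomorphism $\Hb_N\cong\Hb_{N-2}\oplus\Hb_{N-3}$ for $N>0$.
\item Goncharov's formula defines a coproduct $\Hb\to\Hb\otimes\Hb$. In the Hoffman basis, the product of $\Hb$ is the shuffle of indices and the coproduct is their deconcatenation.
\item There are free generators of $\gmot$, with coefficients in $\Z_{(2)}$, such that
$$\sigma_{2k+1}\equiv\sum_{i=0}^{k-1}\binom{k-1}{i}T_2^{\,i}\,T_3\,T_2^{\,k-1-i}(\sa)\pmod 2.$$
\end{enumerate}
\end{thm}

No filtration is involved in these statements, and products are not discarded. Thus they answer both of Keilthy's questions modulo $2$. We also find that the depth and block filtrations on $\Hb$ are opposite, and that the depth graded dimensions are binomial coefficients. This is the pattern which Machide \cite{machide} observed, up to weight $22$, for the double shuffle relations over $\F$. Returning to characteristic zero, we prove that motivic MZVs over $\Z_{(2)}$ form a free divided power algebra and admit an $f$-alphabet. Our explicit formulas hold only modulo $2$: we do not obtain a closed formula for the rational $\sigma_{2k+1}$, and we do not prove the Broadhurst--Kreimer conjecture itself.

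The closest earlier result is the key step of \cite{brown}. It says that, on Hoffman elements and modulo lower level, the motivic derivations are $2$-adically dominated by deconcatenation, and it rests on Zagier's evaluation of $\z(2,\ldots,2,3,2,\ldots,2)$ \cite{zagier}. We instead obtain $T_2$ and $T_3$ as leading terms of elements of $\Gal(\overline{\Q}/\Q)$. The use of such leading terms goes back to Deligne and Ihara \cite{deligne,ihara}, and Markarian \cite{markarian} uses them modulo $2$ to interpret \cite{openai}. The idea of producing higher generators as commutators with a lift of a generator of the cyclotomic Galois group is used by Sharifi \cite{sharifi} at odd primes. Our argument recovers the basis theorems of Brown and Hirose along the way, without Zagier's formula.

\section{Motivic background}
We follow the conventions of \cite{brown,keilthy}. The graded $\Q$-algebra $\cH$ is spanned by the motivic iterated integrals $\im(0;w;1)$, where $w$ is a word in $e_0,e_1$ and $e_i$ stands for $\frac{dz}{z-i}$. They multiply by the shuffle product. For an index $\bk=(k_1,\ldots,k_r)$ of weight $|\bk|$, we put
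$$w_\bk:=e_1e_0^{k_1-1}\cdots e_1e_0^{k_r-1},\qquad \zm(\bk):=(-1)^r\im(0;w_\bk;1).$$
We call $\bk$ a \emph{Hoffman index} if all its entries are $2$ or $3$. The empty index is allowed. Its length $\len(\bk)$ is $r$, and its level $\lev(\bk)$ is the number of entries equal to $3$. There are $d_N$ Hoffman indices of weight $N$.

\begin{thm}[Goncharov, Terasoma \cite{dg,terasoma}; see {\cite[\S2]{brown}}]\label{upper}
We have $\dim_\Q\cH_N\leq d_N$.
\end{thm}

Over any ring, the shuffle algebra on formal symbols $\ic(0;w;1)$ is a Hopf algebra for Goncharov's coproduct \cite{goncharov}
\begin{equation}\label{coproduct}
\Delta\ic(a_0;a_1,\ldots,a_N;a_{N+1})=\sum\prod_{p=0}^{s}\ic(a_{i_p};a_{i_p+1},\ldots,a_{i_{p+1}-1};a_{i_{p+1}})\otimes\ic(a_0;a_{i_1},\ldots,a_{i_s};a_{N+1}).
\end{equation}
The sum is over $0=i_0<i_1<\cdots<i_{s+1}=N+1$. A symbol with empty integrand is $1$, any other symbol with equal endpoints is $0$, and $\ic(1;a_1,\ldots,a_n;0)=(-1)^n\ic(0;a_n,\ldots,a_1;1)$. This coproduct is dual to the Ihara group law on group-like series. It descends to a coaction $\cH\to\cH/\zm(2)\cH\otimes\cH$.

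We pair words with words, or with the corresponding symbols, by $\langle u,v\rangle=\delta_{u,v}$. A polynomial $\psi$ in $e_0,e_1$ is \emph{primitive} if it is primitive for the coproduct $\delta$ given by $\delta(e_i)=e_i\otimes1+1\otimes e_i$, which is dual to the shuffle product. The linearised Ihara action of such a $\psi$ is
\begin{equation}\label{ihara}
\psi\circ u:=D_\psi(u)+u\psi,
\end{equation}
where $D_\psi$ is the derivation with $D_\psi(e_0)=0$ and $D_\psi(e_1)=[\psi,e_1]$. Equivalently, for a word $w$, we look at each pair of neighbouring letters in $e_0we_1$, insert $\psi$ if the pair is $e_0e_1$ and $-\psi$ if it is $e_1e_0$, and sum the results. The motivic Lie algebra $\gmot$ is a graded space of Lie polynomials in $\qpoly$, with bracket $\{\psi,\varphi\}=\psi\circ\varphi-\varphi\circ\psi$. It acts on $\cH$ by derivations, namely by the transposes of the operators \eqref{ihara}.

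\begin{defn}
Let $R:=\Z_{(2)}$. Define $\cH^R$ to be the $R$-span of all $\im(0;w;1)$, and let $\Hb:=\cH^R/2\cH^R$. Let $\cX_N\subset\qpoly$ and $\Xb_N\subset\fpoly$ be the duals of $\cH_N$ and $\Hb_N$. These consist of the polynomials of degree $N$ which are orthogonal to all relations in $\cH_N$ and $\Hb_N$ respectively. Put $\Xb:=\bigoplus_N\Xb_N$.
\end{defn}

The module $\cH^R_N$ is finitely generated and torsion free, hence free. Its dual is $\cX_N\cap R\langle e_0,e_1\rangle$, and $\Xb_N$ is the reduction of this lattice modulo $2$. It is therefore also the reduction of $(\cX_N\otimes\Q_2)\cap\Z_2\langle e_0,e_1\rangle$, and
\begin{equation}\label{dims}
\dim_\F\Xb_N=\dim_\F\Hb_N=\dim_\Q\cH_N\leq d_N.
\end{equation}

\section{Two substitution operators}
In this section we work over $\F$.

\begin{defn}
Define Lie polynomials
\begin{align*}
\tau_2&:=[e_0,e_1]=e_0e_1+e_1e_0,\\
\tau_3&:=[e_0,[e_0,e_1]]+[e_1,[e_1,e_0]]=e_0^2e_1+e_1e_0^2+e_0e_1^2+e_1^2e_0,
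\end{align*}
and operators $T_j(u):=\tau_j\circ u$ on $\fpoly$. For a Hoffman index $\bk=(k_1,\ldots,k_r)$, let
$$P_\bk:=T_{k_r}\cdots T_{k_1}(1).$$
\end{defn}

The element $\tau_3$ is the reduction of $\sigma_3$. The element $\tau_2$ has no counterpart in $\gmot$.

\begin{defn}
The \emph{code} of a word $w$ is obtained from $e_0we_1$ by recording, for each pair of neighbouring letters, $\sa$ if they differ and $\sr$ if they agree. The \emph{block degree} of $w$ is the number of letters $\sr$ in its code.
\end{defn}

This is the block degree used in \cite{keilthy}: if the alternating blocks of $e_0we_1$ have lengths $l_1,\ldots,l_n$, the code is $\sa^{l_1-1}\sr\,\sa^{l_2-1}\sr\cdots\sr\,\sa^{l_n-1}$. Coding is a bijection from words in $e_0,e_1$ to words in $\sa,\sr$ with an odd number of letters $\sa$. The empty word has code $\sa$. For a Hoffman index $\bk$, the block degree of $w_\bk$ is $\lev(\bk)$.

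\begin{lem}\label{rules}
On codes, $T_2$ and $T_3$ are the derivations of Theorem \ref{main}.
\end{lem}
\begin{proof}
The operator $T_j$ inserts $\tau_j$ at each letter $\sa$ of the code in turn. Inserting the two words of $\tau_2$ between $e_0$ and $e_1$ gives $\sr\sa\sr$ and $\sa\sa\sa$. The four words of $\tau_3$ give $\sr\sr\sa\sr$, $\sa\sa\sr\sa$, $\sr\sa\sr\sr$ and $\sa\sr\sa\sa$. As $\tau_2$ and $\tau_3$ are symmetric in $e_0,e_1$, insertion between $e_1$ and $e_0$ has the same effect.
\end{proof}

The next lemma is the reason that the Hoffman basis appears.

\begin{lem}\label{reading}
Let $\bk$ be a Hoffman index, and let $\bl$ be any index whose entries are all at least $2$. Then $\langle P_\bk,w_\bl\rangle=\delta_{\bk,\bl}$. In particular, the $P_\bk$ are linearly independent.
\end{lem}
\begin{proof}
Let $J$ be the two-sided ideal generated by $e_1^2$. For $j=2,3$ we have $\tau_j\equiv e_1e_0^{j-1}+e_0^{j-1}e_1$ modulo $J$, and so
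$$[\tau_j,e_1]\equiv 2e_1e_0^{j-1}e_1=0\pmod J.$$
Hence $D_{\tau_j}$ takes values in $J$, and $T_j(u)\equiv u\tau_j$. It follows that
$$P_\bk\equiv(e_1e_0^{k_1-1}+e_0^{k_1-1}e_1)\cdots(e_1e_0^{k_r-1}+e_0^{k_r-1}e_1)\pmod J.$$
We may assume that $\bk$ and $\bl$ are non-empty. The word $w_\bl$ does not contain $e_1^2$, and it ends in $e_0$. Suppose that in expanding the product we take the second term from some factor. To avoid $e_1^2$ we must take the second term from every later factor, and the resulting word ends in $e_1$. So only the product of the first terms, which is $w_\bk$, can equal $w_\bl$.
\end{proof}

\section{The Hoffman expansion}
The essential point is that both operators respect the relations among motivic MZVs.

\begin{prop}\label{key}
For every Hoffman index $\bk$, the polynomial $P_\bk$ lies in $\Xb$.
\end{prop}

The proof uses the Galois action on the fundamental group, and is given in Section \ref{galois}. It depends only on Theorem \ref{upper} and Lemma \ref{reading} among the statements above.

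\begin{thm}\label{expansion}
The Hoffman elements $\zm(\bk)$ form an $R$-basis of $\cH^R$. Their images in $\Hb$ form the basis dual to $\{P_\bk\}$. Thus, for every word $w$,
\begin{equation}\label{formula}
\im(0;w;1)\equiv\sum_{\bk}\langle P_\bk,w\rangle\,\zm(\bk)\pmod{2\cH^R},
\end{equation}
where $\bk$ runs over the Hoffman indices.
\end{thm}
\begin{proof}
By Lemma \ref{reading} and Proposition \ref{key}, the $P_\bk$ with $|\bk|=N$ are $d_N$ independent elements of $\Xb_N$. By \eqref{dims} they form a basis, and by Lemma \ref{reading} the dual basis of $\Hb_N$ is given by the Hoffman elements. As $\cH_N^R$ is a free module of finite rank over the local ring $R$, these form an $R$-basis by Nakayama's lemma.
\end{proof}

The first sentence of the theorem is the combination of the results of Brown \cite{brown} and Hirose \cite{hirose}. Formula \eqref{formula} is Theorem \ref{main}(i).

Let $\partial_j$ denote the transpose of $T_j$. On codes, $\partial_2$ is the sum over all ways of replacing one factor $\sa\sa\sa$ or $\sr\sa\sr$ by $\sa$. Likewise, $\partial_3$ is the sum over all ways of replacing one factor $\sa\sa\sr\sa$, $\sa\sr\sa\sa$, $\sr\sr\sa\sr$ or $\sr\sa\sr\sr$ by $\sa$.

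\begin{cor}\label{recursion}
The operators $\partial_2$ and $\partial_3$ descend to $\Hb$, and for $N>0$ they give an isomorphism
$$(\partial_2,\partial_3):\Hb_N\xrightarrow{\ \sim\ }\Hb_{N-2}\oplus\Hb_{N-3}.$$
Consequently, a linear combination $\xi$ of words of length $N>0$ is a relation in $\Hb$ if and only if $\partial_2\xi$ and $\partial_3\xi$ are relations.
\end{cor}
\begin{proof}
We have $T_jP_\bk=P_{(\bk,j)}$. Hence $T_j$ preserves $\Xb$, and $(T_2,T_3)$ maps the basis of $\Xb_{N-2}\oplus\Xb_{N-3}$ bijectively to that of $\Xb_N$. Now take transposes.
\end{proof}

\begin{remark}
The corresponding criterion over $\Q$ \cite[Theorem 3.3]{brown} needs one operator for every odd weight below $N$, and leaves the coefficient of $\zm(N)$ undetermined. Corollary \ref{recursion} needs two operators, and leaves nothing undetermined.
\end{remark}

\begin{example}
The code of $\zm(1,4)$ is $\sa\sr\sa\sr\sr\sa$. Applying $\partial_2$ gives $\sa\sa\sr\sa$, which is the code of $\zm(3)$. Applying $\partial_3$ gives $\sa\sa\sa$, which is the code of $\zm(2)$. Hence $\zm(1,4)\equiv\zm(3,2)+\zm(2,3)$. The code $\sa\sa\sr\sr\sr\sa$ of $\zm(5)$ is annihilated by both operators, so $\zm(5)\equiv0$. Both results agree with Example \ref{lowweight}.
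\end{example}

\begin{cor}
If all entries of $\bl$ are at least $2$, and one of them is at least $4$, then $\zm(\bl)\in2\cH^R$.
\end{cor}
\begin{proof}
Combine \eqref{formula} with Lemma \ref{reading}.
\end{proof}

\section{The Hopf algebra structure}
We now show that, modulo $2$, the value $\zm(2)$ is a primitive element like any other.

\begin{thm}\label{hopf}
The coproduct \eqref{coproduct} descends to $\Hb$, and makes it a Hopf algebra. For Hoffman indices $\bk$ and $\bl$, the product $\zm(\bk)\zm(\bl)$ in $\Hb$ is the sum of $\zm(\mathbf{m})$ over all shuffles $\mathbf{m}$ of the sequences $\bk$ and $\bl$, counted with multiplicity. The coproduct is
$$\Delta\zm(k_1,\ldots,k_r)=\sum_{i=0}^r\zm(k_{i+1},\ldots,k_r)\otimes\zm(k_1,\ldots,k_i).$$
\end{thm}
\begin{proof}
Since $\tau_j$ and $D_{\tau_j}(e_i)$ are primitive, we have
$$\delta T_j=(T_j\otimes1+1\otimes T_j)\delta.$$
Hence $\delta P_{\mathbf m}$ is the sum of $P_\bk\otimes P_\bl$ over all ways of splitting $\mathbf{m}$ into two complementary subsequences $\bk$ and $\bl$. As $\delta$ is dual to the product, the first formula follows from Theorem \ref{expansion}.

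Let $\circledast$ be the associative product on $\fpoly$ which is dual to \eqref{coproduct}. A primitive element $\psi$ vanishes on $1$ and on products of symbols of positive weight. So in computing $\psi\circledast u$ we need only the terms of \eqref{coproduct} whose left factor contains exactly one non-empty integral. That integral must have different endpoints. Moreover $\psi$ is unchanged by reversal of words, because the antipode sends $\psi$ to $-\psi=\psi$. Comparing with the description following \eqref{ihara}, we find $\psi\circledast u=\psi\circ u$. Therefore
\begin{equation}\label{concat}
P_\bk=\tau_{k_r}\circledast\cdots\circledast\tau_{k_1},\qquad P_\bl\circledast P_\bk=P_{(\bk,\bl)}.
\end{equation}
Thus $\Xb$ is a subalgebra for $\circledast$, which says that $\Delta$ descends to $\Hb$. The formula for $\Delta$ is dual to \eqref{concat}. Finally, a connected graded bialgebra is a Hopf algebra.
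\end{proof}

We record the dual statement for later use. Let $t_2,t_3$ be primitive variables of weights $2$ and $3$. Then
\begin{equation}\label{pi}
\pi:\tpoly\to\Xb,\qquad t_{k_1}\cdots t_{k_r}\mapsto P_{(k_1,\ldots,k_r)}
\end{equation}
is an isomorphism of coalgebras, and an anti-isomorphism of algebras for $\circledast$. As we are in characteristic $2$, it preserves commutators as well as squares.

\begin{remark}\label{odd}
Goncharov's coproduct does not descend modulo any odd prime. The reduced coproducts of the words for $\zm(4)$ and $\zm(1,3)$ have images $0$ and $-\zm(2)\otimes\zm(2)$, while $\zm(4)=4\zm(1,3)$.
\end{remark}

\section{The block and depth filtrations}
\begin{defn}
Let $\mathcal{B}_n\Hb$ be the span of the $\im(0;w;1)$ with $w$ of block degree at most $n$. Let $\mathcal{D}_r\Hb$ be the span of those for which $w$ has at most $r$ letters $e_1$.
\end{defn}

Over $\Q$, the depth filtration is contained in the block filtration \cite[\S1]{ck}. Modulo $2$ the two are opposite.

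\begin{thm}\label{filtrations}
The Hoffman elements of level at most $n$ form a basis of $\mathcal{B}_n\Hb$, and those of length at most $r$ form a basis of $\mathcal{D}_r\Hb$. In particular,
$$\Hb_N=\mathcal{D}_r\Hb_N\oplus\mathcal{B}_{N-2r-2}\Hb_N$$
for all $N$ and $r$, and
$$\sum_{N,r\geq0}\dim\gr^{\mathcal{D}}_r\Hb_N\;s^rt^N=\frac{1}{1-s(t^2+t^3)},\qquad\text{that is,}\qquad\dim\gr_r^{\mathcal D}\Hb_N=\binom{r}{N-2r}.$$
\end{thm}
\begin{proof}
By Lemma \ref{rules}, $T_2$ does not lower the block degree and $T_3$ raises it by at least one. Every word of $\tau_2$ and $\tau_3$ contains $e_1$, so each operator adds at least one letter $e_1$. Hence every word of $P_\bk$ has block degree at least $\lev(\bk)$ and at least $\len(\bk)$ letters $e_1$. By \eqref{formula}, $\mathcal{B}_n\Hb$ and $\mathcal{D}_r\Hb$ lie in the stated spans. The reverse inclusions hold by definition. The remaining claims follow from $|\bk|=2\len(\bk)+\lev(\bk)$.
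\end{proof}

\begin{cor}
A motivic MZV whose weight is more than three times its depth lies in $2\cH^R$.
\end{cor}

\begin{remark}
Machide \cite{machide} considers the $\F$-vector space defined by the extended double shuffle relations. This surjects onto $\Hb$, compatibly with depth. So the binomial coefficients that he found are lower bounds for its depth graded dimensions in every weight.
\end{remark}

\section{Generators of the motivic Lie algebra}
In characteristic $2$ a primitive element need not be a Lie polynomial. We recall the standard description \cite{mm,reutenauer}. In a free associative algebra over $\F$, let $L$ be the space of Lie polynomials and $\mathcal{P}$ the space of primitive elements. Then $[\mathcal{P},\mathcal{P}]\subset L$, and $\mathcal{P}$ has basis $\{b^{2^j}\}$, where $j\geq0$ and $b$ runs over a basis of $L$. Hence $\eta\mapsto\eta^2$ induces an additive bijection $\mathcal{P}\to\mathcal{P}/L$.

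\begin{lem}\label{lie}
An element $\xi\in\tpoly$ is a Lie polynomial in $t_2,t_3$ if and only if $\pi(\xi)$ is a Lie polynomial in $e_0,e_1$.
\end{lem}
\begin{proof}
Let $L\subset\mathcal{P}\subset\fpoly$ be as above, and let $\psi,\varphi\in\mathcal{P}$. The derivation $D_\psi$ maps $e_0$ and $e_1$ into $L$, and so it preserves $L$. Since $D_\psi(\eta^2)=[\eta,D_\psi\eta]$, it maps all of $\mathcal{P}$ into $L$. By \eqref{ihara},
$$\{\psi,\varphi\}\in L,\qquad\psi\circledast\psi\equiv\psi^2\pmod L.$$
The first statement shows that $\pi$ sends Lie polynomials to Lie polynomials.

Conversely, suppose that $\pi(\xi)\in L$. Then $\xi$ is primitive, and we can write $\xi=\xi_0+\eta^2$ with $\xi_0$ a Lie polynomial and $\eta$ primitive. The second statement gives $\pi(\eta)^2\in L$. Hence $\pi(\eta)=0$, and $\xi=\xi_0$.
\end{proof}

Let $\mathfrak{g}^R:=\gmot\cap R\langle e_0,e_1\rangle$, and let $\gb\subset\fpoly$ be its reduction modulo $2$. For $k\geq1$ put
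$$s_{2k+1}:=\ad(t_2)^{k-1}(t_3)=\sum_{i=0}^{k-1}\binom{k-1}{i}t_2^{\,i}\,t_3\,t_2^{\,k-1-i}.$$
By Lazard elimination \cite[Chapter 0]{reutenauer}, the free Lie algebra on $t_2,t_3$ is the direct sum of $\F t_2$ and the free Lie algebra on the $s_{2k+1}$. Accordingly, the products
\begin{equation}\label{lazard}
t_2^{\,n}\,s_{i_1}\cdots s_{i_r},\qquad n,r\geq0,\quad i_1,\ldots,i_r\geq3\text{ odd},
\end{equation}
form a basis of $\tpoly$.

\begin{thm}\label{generators}
Under the Ihara bracket, $\F\tau_2\oplus\gb$ is the free Lie algebra on $\tau_2$ and $\tau_3$. The Lie algebra $\gb$ is freely generated by the elements
$$\overline{\sigma}_{2k+1}:=\pi(s_{2k+1})=\{\tau_2,\{\tau_2,\ldots,\{\tau_2,\tau_3\}\ldots\}\},\qquad k\geq1.$$
Any homogeneous lifts $\sigma_{2k+1}\in\mathfrak{g}^R$ of these freely generate $\mathfrak{g}^R$ over $R$, and $\gmot$ over $\Q$.
\end{thm}
\begin{proof}
An element $\sigma\in\gmot$ of weight $N$ equals $\sigma\circ1$, and so lies in $\cX_N$. If it has coefficients in $R$, it is a Lie polynomial over $R$, because the free Lie ring is a direct summand of the free associative ring. By Lemma \ref{lie}, $\gb_N$ is contained in the image under $\pi$ of the Lie polynomials of weight $N$ in $t_2,t_3$.

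For $N\geq3$ this image has the dimension of the weight $N$ part of a free Lie algebra on generators of weights $3,5,7,\ldots$. By \cite{brown} this is the dimension of the weight $N$ part of $\gmot$, and hence of $\gb_N$. So the inclusion is an equality. As $\gmot$ vanishes in weights below $3$, the first two claims follow.

The lifts define a map from a free Lie algebra over $R$ to $\mathfrak{g}^R$. In each weight it is a map of free modules of finite rank which is bijective modulo $2$, and so it is bijective.
\end{proof}

This completes the deduction of Theorem \ref{main} from Proposition \ref{key}. We also obtain a lifting of the kind asked for in \cite{keilthy}.

\begin{cor}\label{lifting}
Let $\psi\in\gb$ be non-zero and homogeneous of degree $n$ in the $\overline{\sigma}_{2k+1}$. Then the part $\psi_n$ of $\psi$ of lowest block degree has block degree exactly $n$, and
$$\psi=\sum_{\lev(\bk)=n}\langle\psi_n,w_\bk\rangle P_\bk.$$
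This formula defines an isomorphism of Lie algebras from the block graded Lie algebra of $\gb$ to $\gb$.
\end{cor}
\begin{proof}
The element $\psi$ is a combination of the $P_\bk$ of level $n$, and so its words have block degree at least $n$. By Lemma \ref{reading} the coefficient of $P_\bk$ is $\langle\psi,w_\bk\rangle$, and $w_\bk$ has block degree $n$. This proves the first two claims. They show that the degree in the $\overline\sigma_{2k+1}$, which is a grading of Lie algebras, splits the block filtration.
\end{proof}

\section{An integral $f$-alphabet}
We now return to characteristic zero. We use two facts on Lyndon words \cite[Theorems 5.1 and 6.1]{reutenauer}. First, over any ring, a Lie polynomial is determined by its coefficients on Lyndon words, and these may be prescribed freely. Second, the monomials $\prod_u u^{n_u}/n_u!$ in Lyndon words $u$, taken for the shuffle product, form a $\Z$-basis of the shuffle algebra. In particular, $h^n/n!\in\cH^R$ for every $h\in\cH^R$ of positive weight.

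\begin{thm}\label{divided}
The algebra $\cH^R$ is the free divided power algebra over $R$ on the elements $\zm(\bk)$, where $\bk$ runs over the Lyndon words in $\{3<2\}$. That is, the monomials $\prod_\bk\zm(\bk)^{n_\bk}/n_\bk!$ form an $R$-basis.
\end{thm}
\begin{proof}
There are $d_N$ such monomials in weight $N$, by unique factorisation into Lyndon words. So it is enough to show that they span, which we do by induction on $N$.

Let $N>0$, and let $E\subset\cH_N^R$ be the span of all products of elements of positive weight and all divided powers $h^n/n!$ with $n\geq2$. By induction, $E$ lies in the span of our monomials. Suppose that $\psi\in\Xb_N$ vanishes on $E$, and on $\zm(\bk)$ for all Lyndon $\bk$ of weight $N$. By Nakayama's lemma, we need only show that $\psi=0$.

As a functional on the shuffle algebra, $\psi$ vanishes on all the basis monomials other than the Lyndon words themselves. The same is true of any Lie polynomial over $\F$, since it lifts to a Lie polynomial over $\Z$. Hence $\psi$ equals the Lie polynomial with the same coefficients on Lyndon words. By Lemma \ref{lie}, $\psi=\pi(\xi)$ for a Lie polynomial $\xi$ in $t_2,t_3$. The coefficient of $t_{k_1}\cdots t_{k_r}$ in $\xi$ is the value of $\psi$ on $\zm(\bk)$. This vanishes for Lyndon words, and so $\xi=0$.
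\end{proof}

Let $\Gamma:=\bigoplus_{n\geq 0} R\,f_2^n/n!$, and let $R\langle f_3,f_5,\ldots\rangle$ carry the shuffle product, with $f_i$ in weight $i$. Fix lifts $\sigma_i$ as in Theorem \ref{generators}, and let $\nabla_i$ be the derivation of $\cH$ by which $\sigma_i$ acts. Since $\sigma_i$ has coefficients in $R$, the derivation $\nabla_i$ preserves $\cH^R$. The following refines the isomorphism over $\Q$ given in \cite{brown}.

\begin{thm}\label{falphabet}
There is an isomorphism of graded $R$-algebras
$$\phi:\cH^R\xrightarrow{\ \sim\ }R\langle f_3,f_5,\ldots\rangle\otimes_R\Gamma$$
under which $\nabla_i$ becomes deletion of an initial letter $f_i$. It maps the $R$-span of the integrals of block degree at most $n$ onto the span of the terms with at most $n$ odd letters.
\end{thm}
\begin{proof}
By Theorem \ref{divided}, there is a graded homomorphism $\varepsilon:\cH^R\to\Gamma$ which sends $\zm(2)$ to $f_2$ and the other Lyndon generators to $0$. Define
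$$\phi(h):=\sum_{r\geq0}\ \sum_{i_1,\ldots,i_r}f_{i_1}\cdots f_{i_r}\otimes\varepsilon(\nabla_{i_r}\cdots\nabla_{i_1}h).$$
By the Leibniz rule $\phi$ is a homomorphism, and by construction it has the stated compatibility with $\nabla_i$.

Let $\varepsilon_n\in\cX_{2n}$ be the coefficient of $f_2^n/n!$ in $\varepsilon$. We have $\zm(\{2\}^n)=6^n\zm(2)^n/(2n+1)!$ by \cite[\S3]{brown}, and $6^nn!/(2n+1)!$ is a unit in $R$. So $\varepsilon_n$ reduces to $\pi(t_2^n+\rho_n)$, where every word of $\rho_n$ contains $t_3$. The coefficient of $f_{i_1}\cdots f_{i_r}\otimes f_2^n/n!$ in $\phi$ is the functional $\sigma_{i_1}\circ(\cdots\circ(\sigma_{i_r}\circ\varepsilon_n))$, whose reduction is
$$\pi\big((t_2^n+\rho_n)\,s_{i_r}\cdots s_{i_1}\big).$$
When ordered by degree in $t_3$, the arguments of $\pi$ are unitriangular with respect to the basis \eqref{lazard}. Hence these functionals form a basis of $\Xb$. So $\phi$ is bijective modulo $2$, and therefore bijective.

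Inserting a word of odd length between two different letters creates at least one repetition. Thus $\nabla_i$ lowers block degree, and an integral of block degree at most $n$ is sent to terms with at most $n$ odd letters. The Hoffman elements of level at most $n$ are such integrals, and they span a direct summand of $\cH^R$. By \eqref{lazard}, its rank in each weight is the number of basis terms with at most $n$ odd letters. The last claim follows.
\end{proof}

\section{Deriving the operators from the Galois action}\label{galois}
It remains to prove Proposition \ref{key}. We compose paths in $\proj$ from left to right. Let $p$ be the straight path from $0$ to $1$, with the standard tangential base points. Let $X$ be the positive loop around $0$, and let $Y$ be the positive loop around $1$, transported along $p$. These freely generate the pro-$2$ fundamental group $F$ based at $0$. Put
$$M:=\Z_2[[F]]=\Z_2\langle\!\langle x,y\rangle\!\rangle,\qquad x=X-1,\quad y=Y-1,$$
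and let $I$ be the augmentation ideal. We identify $M$ with the module of paths from $0$ to $1$ by $m\mapsto mp$. We identify $I^j/I^{j+1}$ with the polynomials of degree $j$ in $e_0,e_1$ by $x\mapsto e_0$ and $y\mapsto e_1$.

We need two standard facts.
\begin{enumerate}[(A)]
\item \cite{deligne,ihara} An element $g\in\Gal(\overline{\Q}/\Q)$, with $2$-adic cyclotomic character $\chi(g)$, acts on the module of paths by $g(m)=\theta_g(m)f_g$. Here $f_g\in F$, and $\theta_g$ is the ring automorphism given by
$$\theta_g(X)=X^{\chi(g)},\qquad\theta_g(Y)=f_gY^{\chi(g)}f_g^{-1}.$$
Modulo the third term of the lower central series, $f_g$ is $(XYX^{-1}Y^{-1})^{\pm(\chi(g)^2-1)/24}$. This is the \'etale form of $\z(2)=-(2\pi i)^2/24$. For complex conjugation $c$, we have $\chi(c)=-1$ and $f_c=1$.
\item \cite[\S\S4--5]{dg} The $\Q$-span $\Pi_N$ of the topological paths from $0$ to $1$, modulo the $(N+1)$st power of the augmentation ideal, is the Betti realisation of a mixed Tate motive over $\Z$. Its de Rham realisation is the space of polynomials in $e_0,e_1$ truncated in degree $N$, and the comparison isomorphism is given by iterated integration. Its $2$-adic realisation is $\Pi_N\otimes\Q_2=(M/I^{N+1})\otimes\Q$, with the Galois action of (A).
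\end{enumerate}

We first compute some leading terms. We say that an operator $A$ on $M$ has \emph{symbol} $S$ of degree $j$ if, modulo $2$, it maps $I^n$ into $I^{n+j}$ for all $n$ and induces $S$ on the associated graded space $\fpoly$. The symbol of a composite is the composite of the symbols.

\begin{lem}\label{symbols}
Choose $g\in\Gal(\overline{\Q}/\Q)$ with $\chi(g)=5$. Then $A_2:=g-1$ has symbol $T_2$ of degree $2$, and $A_3:=cg-gc$ has symbol $T_3$ of degree $3$.
\end{lem}
\begin{proof}
We work modulo $2$. As $(5^2-1)/24=1$, we have $f_g\equiv1+xy+yx$ modulo $I^3$. Also $(1+x)^5=1+x+x^4+x^5$. Hence
$$\theta_g(x)\equiv x,\qquad\theta_g(y)\equiv y+[xy+yx,y]\pmod{I^4}.$$
So $g-1$ has symbol $u\mapsto D_{\tau_2}(u)+u\tau_2$, which is $T_2$.

Next, $(1+x)^{-1}\equiv1+x+x^2$ modulo $I^3$. So $c-1$ has as its symbol of degree $1$ the derivation $S$ with $S(e_i)=e_i^2$. Since $A_3$ is the commutator of $c-1$ and $g-1$, it has symbol $[S,T_2]$. Now $S(\tau_2)=[e_0^2,e_1]+[e_0,e_1^2]=\tau_3$. The derivation $[S,D_{\tau_2}]$ annihilates $e_0$, and sends $e_1$ to
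$$S([\tau_2,e_1])-D_{\tau_2}(e_1^2)=[\tau_3,e_1]+[\tau_2,e_1^2]-[\tau_2,e_1^2]=[\tau_3,e_1].$$
Thus it equals $D_{\tau_3}$, and $[S,T_2](u)=D_{\tau_3}(u)+uS(\tau_2)=T_3(u)$.
\end{proof}

Let $V_N\subset\Pi_N\otimes\Q_2$ be the $\Q_2$-span of the Galois orbit of $p$. We filter it by the powers of $I$.

\begin{lem}\label{orbit}
For $j\leq N$ we have $\gr^jV_N\subset\cX_j\otimes\Q_2$. In particular, $\dim V_N\leq d_0+\cdots+d_N$.
\end{lem}
\begin{proof}
Let $G_B$ and $G_{dR}$ be the Betti and de Rham motivic Galois groups of mixed Tate motives over $\Z$. Let $W\subset\Pi_N$ be the smallest $G_B$-subrepresentation containing $p$. The Galois group acts on $2$-adic realisations by tensor automorphisms, and hence through $G_B(\Q_2)$. So $V_N\subset W\otimes\Q_2$.

The comparison isomorphism sends $p$ to the truncation of the generating series $\Phi$ of the iterated integrals along $p$. It therefore sends $W\otimes\C$ to the smallest $G_{dR}(\C)$-stable subspace containing $\Phi$. By the construction of $\cH$ \cite[\S2]{brown}, its relations form a $G_{dR}$-stable subspace which annihilates $\Phi$. Hence the image of $W\otimes\C$ lies in $\bigoplus_{j\leq N}\cX_j\otimes\C$.

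The comparison sends $x$ and $y$ to $2\pi i\,e_0$ and $2\pi i\,e_1$, up to terms of higher degree, and $\Phi$ has constant term $1$. So on $\gr^j$ it is multiplication by $(2\pi i)^j$. It follows that $\gr^jW\subset\cX_j$, which proves the first claim. The second follows from Theorem \ref{upper}.
\end{proof}

Reducing modulo $2$ need not commute with taking leading terms. In our case it does, because Lemma \ref{reading} provides as many independent elements modulo $2$ as Lemma \ref{orbit} allows.

\begin{proof}[Proof of Proposition \ref{key}]
For a Hoffman index $\bk$, put $m_\bk:=A_{k_r}\cdots A_{k_1}(1)\in M$. By Lemma \ref{symbols}, the reduction of $m_\bk$ modulo $2$ lies in $I^{|\bk|}$, and its leading term is $P_\bk$.

Let $\Lambda_N:=V_N\cap(M/I^{N+1})$. This is a free $\Z_2$-module of rank at most $d_0+\cdots+d_N$, and it contains the images of the $m_\bk$. By Lemma \ref{reading}, the $m_\bk$ with $|\bk|\leq N$ are linearly independent in $M/(2M+I^{N+1})$. So they span a direct summand of $M/I^{N+1}$, of rank $d_0+\cdots+d_N$. Hence they form a $\Z_2$-basis of $\Lambda_N$.

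Now let $|\bk|=N$. The case $N=0$ is clear, so assume $N>0$. The image of $m_\bk$ in $M/I^N$ is divisible by $2$. Half of it lies in both $V_{N-1}$ and $M/I^N$, and therefore in $\Lambda_{N-1}$. Thus there are $c_\bl\in\Z_2$ such that
$$m:=m_\bk-2\sum_{|\bl|<N}c_\bl\,m_\bl\in I^N.$$
The class of $m$ in $I^N/I^{N+1}$ has coefficients in $\Z_2$, and lies in $\cX_N\otimes\Q_2$ by Lemma \ref{orbit}. Its reduction modulo $2$ is $P_\bk$. Hence $P_\bk\in\Xb_N$.
\end{proof}

\section{Further Remarks}
The appearance of two generators has an arithmetic explanation, although we did not need it. By a theorem of Markshaitis \cite{markshaitis}, the Galois group of the maximal $2$-extension of $\Q$ unramified outside $2$ and $\infty$ is the free pro-$2$ product of $\Z/2\Z$ and $\Z_2$. If the two generators are given degrees $1$ and $2$, as $c$ and $g$ are in Lemma \ref{symbols}, the graded group algebra over $\F$ has Poincar\'e series $(1+t)/(1-t^2-t^3)$.

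The proof of Proposition \ref{key} applies at an odd prime, provided that one can find $d_N$ independent leading terms in each weight $N$. Remark \ref{odd} shows that the answer cannot take the same form, and we do not know a substitute for Lemma \ref{reading} at a general prime.

Finally, Theorem \ref{filtrations} does not determine the depth filtration over $\Q$. The $R$-span of the values of depth at most $r$ is not a direct summand of $\cH^R$, as $\zm(4)=\frac43\zm(2,2)$ already shows. The cusp forms in the Broadhurst--Kreimer conjecture must therefore enter when this span is saturated. By Theorem \ref{falphabet}, the block filtration has no such defect.

\end{document}
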